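# Landau damping without spatial regularity, at the cubic Gevrey-3 threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nonlinear Landau damping for the Vlasov–Poisson system on $\mathbb T^d\times\mathbb R^d$, near Penrose-stable equilibria, for perturbations that are Gevrey-3 in velocity and merely $L^p$ in position, with $p>d/2$. If the Gevrey radius is $\lambda$, the size $\epsilon$ of the perturbation may be as large as $c\lambda^3$, and the density loses only $O(\epsilon^{1/3})$ of that radius.

## 1. Introduction

Give $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ its normalized measure, let $\Delta^{-1}$ annihilate constants, and consider

$$\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad E=\nabla\Delta^{-1}\rho,\qquad \rho=\int(F-M)\,dv,\tag{1.1}$$

with $F(0)=F_0=M(v)+f_0(x,v)$. The profile is $g(t,x,v)=F(t,x+tv,v)-M(v)$.

### Previous results

Mouhot and Villani [MV] proved nonlinear Landau damping for analytic and nearly analytic data. Bedrossian, Masmoudi and Mouhot [BMM], and then Grenier, Nguyen and Rodnianski [GNR], treated the Fourier weights $e^{\lambda\langle k,\xi\rangle^s}$ with $s>1/3$.

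The strongest global theorem I know is that of Ionescu, Pausader, Wang and Widmayer [IPWW, Theorem 1.1], which reaches $s=1/3$. Like its predecessors, it requires Gevrey regularity in both $x$ and $v$. Its smallness threshold is an unspecified function of $\lambda$, and it loses a fixed fraction of the radius. For data that are rough in $x$, there are recent local well-posedness results on $\mathbb R^d$ [JT, N].

Plasma echoes [MV, B] suggest that the critical radius for data of size $\epsilon$ is $\epsilon^{1/3}$. Zillinger [Z] proved stability near vacuum, up to times $\epsilon^{-N}$, with radius $\epsilon^\beta$ for some $\beta<1/3$. Luo [Lu] recently constructed solutions of size $O(\epsilon)$ and radius $\epsilon^{1/3}$ whose profiles diverge in a Sobolev norm.

### The new result

Write $r=\langle\xi\rangle$ and $\|u\|_{\lambda,\sigma'}=\|r^{\sigma'}e^{\lambda r^{1/3}}\hat u\|_{L^2(\mathbb R^d)}$. Put $s_0=2d+20$ and $\sigma=3s_0$. Fix a Gevrey-2 partition of unity $\varphi_j=\varphi(\cdot-j)$, $j\in\mathbb Z^d$, with $\varphi$ supported in $[-1,1]^d$. Define

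$$\|f\|_{\mathcal X^p_\lambda}=\sum_j\Big\|\,\|\varphi_jf(x,\cdot)\|_{\lambda,\sigma}\Big\|_{L^p_x}.$$

This norm contains no $x$-derivative. For smooth data, let $\|\cdot\|^\sharp_{\lambda,\sigma'}$ be the Gevrey norm on $\mathbb T^d\times\mathbb R^d$ defined with $r=\langle k,\xi\rangle$, and put $\|f\|_{\mathcal Y_{\lambda,\sigma'}}=\sum_j\|\varphi_jf\|^\sharp_{\lambda,\sigma'}$.

We assume that $M$ is real and that, for some $\lambda_0\in(0,1]$,

$$\sum_j\|\varphi_jM\|_{\lambda_0,\sigma}<\infty,\qquad 1+\int_0^\infty e^{-zs}s\widehat M(sk)\,ds\ne0\quad(\operatorname{Re}z\ge0,\ k\neq0).\tag{1.2}$$

By a *solution* we mean that $\int_0^T(\|E\|_\infty+t\|\nabla E\|_\infty)\,dt<\infty$ for all $T$, that $E=\nabla\Delta^{-1}\rho$, and that $F(t)$ is the push-forward of $F_0$ by the characteristics $(X,V)$. These are well defined: the one starting at $(y,v)$ is $X=y+tZ$, $V=\dot X$, where $Z$ is obtained by Picard iteration from

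$$Z(t)=v+\int_0^t(1-s/t)\,E(s,y+sZ(s))\,ds.\tag{1.3}$$

**Theorem 1.** *Let $d\ge1$, let $p\in[1,\infty]$ with $p>d/2$, and assume (1.2). There are $c,C_0,C>0$, depending only on $d,p,M,\lambda_0$, with the following property. Let $0<\lambda\le\lambda_0$, let $f_0$ be real, and suppose that*

$$\|f_0\|_{\mathcal X^p_\lambda}\le\epsilon\le c\lambda^3 .$$

*Then $\lambda':=\lambda-C_0\epsilon^{1/3}\ge0.97\lambda$, and the following hold.*

*(a) There is a unique global solution of (1.1). For $t\ge0$ and $k\ne0$,*

$$|\hat\rho(t,k)|\le C\epsilon\,\langle tk\rangle^{-\sigma/2}e^{-\lambda'\langle tk\rangle^{1/3}}.\tag{1.4}$$

*(b) As $t\to\infty$, the maps $(X-tV,V)$ converge uniformly, with error at most $C\epsilon e^{-\lambda't^{1/3}}$. The profile $g(t)$ converges strongly in $L^1$ to a limit $g_\infty$.*

*(c) If also $\|f_0\|_{\mathcal Y_{\lambda,\sigma}}\le\epsilon$, then*

$$\big\|e^{\frac23\lambda\langle k\rangle^{1/3}}\hat\rho(t,k)\big\|_{\ell^2(k\neq0)}+\|g(t)-g_\infty\|_{\mathcal Y_{2\lambda/3,0}}\le C\epsilon\,e^{-\frac27\lambda t^{1/3}}.$$

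There are two improvements on [IPWW].

**1. No spatial regularity is needed.** For example, $f_0=h(x)M(v)$ is allowed for every small $h\in L^p$, even if $h$ is unbounded and nowhere continuous. The exponent $d/2$ is critical for the scaling $F\mapsto a^2F(at,ax,v)$.

**2. The threshold is $c\lambda^3$ and the loss of radius is $O(\epsilon^{1/3})$.** This is new even for smooth data, and it matches the instability in Luo's preprint. By [Lu, Theorem 1.1 and the remarks after it], Luo's data ($d=3$) are $O(\epsilon)$, with two velocity moments, both at radius $\epsilon^{1/3}$ and in every Sobolev space. By Cauchy–Schwarz they are $O(\lambda^3)$ in our norms, with $\lambda=\epsilon^{1/3}/2$. That result therefore shows that (c) fails when $c$ is large. We do not use it in the proof.

The hypotheses of [IPWW] imply ours at every smaller radius. Indeed, for a Gevrey-3 multiplier $B$ and an integer $d'>d/2$, Parseval's identity in $j$ gives
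$$\sum_j\langle j\rangle^{2d'}\|B(\varphi_jh)\|_2^2\lesssim\sum_{|a|\le d'}\|B(v^ah)\|_2^2,$$
and Cauchy–Schwarz then bounds $\sum_j\|B(\varphi_jh)\|_2$. This handles $f_0$ and the high frequencies of $M$. Since $M\in L^1$, its low-frequency part is an integrable superposition of translates of one band-limited Schwartz function.

Thus (c) recovers the estimate of [IPWW, Theorem 1.1(i)], with summation over velocity cubes in place of polynomial weights. We do not extend the Lipschitz bounds or the wave operators of [IPWW] to rough data.

### Method

We group the particles by their initial position $y$. In the variable $z=(x-y)/t$, each group is a pressureless fluid, and $y$ is only a parameter. High frequencies are then controlled by an energy estimate that counts resonances. The remaining frequencies are controlled by the Penrose condition and an exact fourth-order expansion of the density.

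The change of variables is in the spirit of Bardos and Degond [BD]. For other multi-fluid formulations, see [BEH]. Our weight refines the non-product weight of [IPWW]. We also use Schur's test as in [BMM], a ghost weight in the sense of Alinhac [A], and Loeper's uniqueness argument [Lo].

## 2. Conventions and Fourier estimates

Fix $\gamma\in(0,1)$ with $\gamma\le2-d/p$, and put $\mathfrak e(t)=\min(t^{\gamma-1},t^{-2})$. Let $\delta=K\epsilon$. We choose $K$ large at the end, and then $c$ so small that

$$\delta^{1/3}\le\lambda/100,\qquad \delta\int_0^\infty\mathfrak e\le\tfrac12\delta^{1/3}.\tag{2.1}$$

**Implicit constants never depend on $\lambda$, $\epsilon$ or $K$.**

We regard functions of $r$ as functions of $\xi$, and write $\|Bu\|=\|B\hat u\|_{L^2}$. The low norm is $|u|_*=\|u\|_{2\lambda/3,s_0}$.

A positive, locally Lipschitz function $a(r)$ is a *symbol of order $n$* if $|r\partial_r\log a|\le n$. Then $a(\xi)\lesssim a(\xi')\langle\xi-\xi'\rangle^n$. We call $B(r)$ a *weight* if
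$$0\le\partial_r\log B\le\tfrac\lambda3r^{-2/3}+2\sigma/r.$$
Integrating this inequality gives

$$B(\xi)\lesssim B(\xi')\langle\xi-\xi'\rangle^{2\sigma}e^{\lambda|\xi-\xi'|^{1/3}},\tag{2.2}$$

$$B(\xi_1+\xi_2)\le B(r_1+r_2)\lesssim B(\xi_2)\,e^{\frac23\lambda r_1^{1/3}}\qquad\text{if }r_1\le2r_2,\quad r_i=\langle\xi_i\rangle.\tag{2.3}$$

**Lemma 2.** *Let $B$ be a weight, $b$ a real vector field, and $a\le1$ a symbol of order 2. Then*

$$\|B(uv)\|\lesssim|u|_*\|Bv\|+\|Bu\|\,|v|_*,\tag{2.4}$$

$$|\operatorname{Re}\langle B(b\cdot\nabla u),Bu\rangle|\lesssim|b|_*\|r^{1/6}Bu\|^2+|u|_*\|Bb\|\,\|Bu\|,\tag{2.5}$$

$$\int aB^2|\widehat{b\cdot\nabla u}|\,|\hat u|\,d\xi\lesssim|b|_*\|(ar)^{1/2}Bu\|^2+|u|_*\|Bb\|\,\|Bu\|.\tag{2.6}$$

*Proof.* We use Young's inequality and the bound $\|re^{\frac23\lambda r^{1/3}}\hat u\|_{L^1}\lesssim|u|_*$. With (2.3), they give (2.4).

For (2.5), integration by parts bounds $\operatorname{Re}\langle b\cdot\nabla Bu,Bu\rangle$ by $C|b|_*\|Bu\|^2$. The commutator has kernel $(B(\xi)-B(\xi_2))\,\hat b(\xi_1)\cdot i\xi_2\,\hat u(\xi_2)$, where $\xi=\xi_1+\xi_2$. If $r_1\le r_2/2$, then $r\approx r_2$, and the mean value theorem gives
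$$r_2|B(\xi)-B(\xi_2)|\lesssim r_2^{1/3}B(\xi_2)\,r_1e^{\frac23\lambda r_1^{1/3}}.$$
This yields the first term. If $r_1>r_2/2$, then (2.3) with the indices exchanged yields the second.

The same splitting, without the commutator, proves (2.6). ∎

Suppose $u$ is supported in a cube of side 10. Then $u=\tilde\chi u$ for a Gevrey-2 cutoff $\tilde\chi$, whose Fourier transform is $O(e^{-c'|\xi|^{1/2}})$. If $W$ is a weight times a symbol, (2.2) therefore gives, for each $n>d$,

$$W(\xi)|\hat u(\xi)|\lesssim_n\int\langle\xi-\xi'\rangle^{-n}W(\xi')|\hat u(\xi')|\,d\xi'\lesssim\|Wu\|.\tag{2.7}$$

## 3. The fluid formulation and the initial layer

Until Section 7 we use the truncated field
$$E=\mathbf 1_{t\ge1/N}\,\psi(D_x/N)\nabla\Delta^{-1}\rho .$$
Here $\psi$ is smooth and even, $0\le\psi\le1$, $\psi=1$ on $|\xi|\le1$, and $\psi=0$ on $|\xi|\ge2$. The force kernel is now smooth and $F_0\in L^1$. The usual contraction argument for characteristics thus gives a global solution, and each $\hat\rho(\cdot,k)$ is continuous. All estimates will be uniform for large $N$.

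For a label $\alpha=(y,j)\in\mathbb T^d\times\mathbb Z^d$, write $\int d\alpha=\sum_j\int dy$ and put
$$M_j=\varphi_jM,\qquad \mu_j=\|M_j\|_{\lambda_0,\sigma},\qquad a_\alpha=\|\varphi_jf_0(y,\cdot)\|_{\lambda,\sigma}.$$
Let $\chi$ be a Gevrey-2 cutoff, equal to 1 on $[-3,3]^d$ and supported in $[-4,4]^d$. Set
$$\mathcal E_\alpha(t,z)=\chi(z-j)E(t,y+tz).$$
We usually omit the subscript $\alpha$.

Solve $\dot Z=t^{-2}Q$, $\dot Q=t\mathcal E(t,Z)$, with $Z(0)=v$ and $Q(0)=0$. This is (1.3) with the cutoff inserted. While $\int_0^t\|\mathcal E\|_{W^{1,\infty}}\le1/4$, we have $|Z-v|\le1/4$ and $|\nabla_vZ-I|\le1/2$. So $v\mapsto Z$ is a diffeomorphism, and $y+tZ$ is the true characteristic for $v\in\operatorname{supp}\varphi_j$.

Define $q(t,Z)=Q$. Let $n(t)$ be the push-forward of $\varphi_jF_0(y,\cdot)$ by $Z$, and let $m=n-M_j$. These functions are supported in $j+[-5,5]^d$, and $\chi(\cdot-j)=1$ on the supports of $n$ and $M_j$. They satisfy

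$$\partial_tq+t^{-2}q\cdot\nabla q=t\mathcal E,\qquad\partial_tn+t^{-2}\nabla\cdot(nq)=0,\tag{3.1}$$

$$\partial_tm+t^{-2}q\cdot\nabla m=-t^{-2}\big[m\,\nabla\cdot q+\nabla\cdot(M_jq)\big],\tag{3.2}$$

$$\hat\rho(t,k)=\int e^{-ik\cdot y}\,\hat m_\alpha(t,tk)\,d\alpha.\tag{3.3}$$

The function $q$ is Gevrey-2, because that class is stable under flows, composition and inversion [K]. In energy estimates for the linear equation (3.2), we may keep $q$ fixed and mollify $m(0)$ and $M_j$ with a Gevrey-2 kernel. This does not increase $a_\alpha$ or $\mu_j$, and Fatou's lemma removes the mollification. All energy computations below are justified in this way.

**Lemma 3.** *Let $\ell(t)=\ell_0-\delta\int_0^t\mathfrak e$, with $\ell_0\in[\frac34\lambda,\lambda]$, and let $s_0\le\sigma'\le\sigma-1$. Put $S(t)=\|\mathcal E(t)\|_{\ell(t),\sigma'+1}$. Suppose that on $[0,T]$*
$$J(t):=\int_0^tsS(s)\,ds\le\eta\,t^2\mathfrak e(t),$$
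*where $\eta/\delta$ is sufficiently small. Then $q$ and $m$ are defined on $[0,T]$, and*
$$\int_0^TS\lesssim\eta,\qquad\|q(t)\|_{\ell(t),\sigma'+1}\le J(t),\qquad\|m(t)\|_{\ell(t),\sigma'}\lesssim a_\alpha+\mu_j\int_0^tS.$$

*Proof.* We have $\int_0^tS=J(t)/t+\int_0^ts^{-2}J\lesssim\eta$, so the construction above applies. By (2.1), $\ell\ge\frac23\lambda$.

While $|q|_*\le2\eta t^2\mathfrak e$, the term coming from $\dot\ell=-\delta\mathfrak e$ absorbs (2.5) in the energy estimate for $q$. Hence $\frac d{dt}\|q\|_{\ell,\sigma'+1}\le tS$. By continuity, the bound on $q$ holds on all of $[0,T]$.

For $m$, the first term of (2.5) is absorbed in the same way. By (2.4),
$$\tfrac d{dt}\|m\|_{\ell,\sigma'}\lesssim t^{-2}J\,\big(\|m\|_{\ell,\sigma'}+\mu_j\big).$$
Gronwall's lemma finishes the proof. ∎

**Lemma 4.** *Let $0<t\le1$ and $B=r^{\sigma-1}e^{\ell r^{1/3}}$ with $0\le\ell\le\lambda$. Put $h_j(y)=\|Bm_{y,j}(t)\|$ and $H=\sum_j\|h_j\|_{L^p}$. Then $\|rB\mathcal E_\alpha(t)\|\lesssim t^{\gamma-1}H$ for every $\alpha$.*

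*Proof.* The operator $\psi(D_x/N)$ is a superposition of translations with bounded total mass, so we may ignore it. Split $E=E^{lo}+E^{hi}$, where $E^{lo}=\psi(tD_x)E$.

By (3.3), $\rho(x)=\sum_j\int m_{x-tz,j}(z)\,dz$, so $\|\rho\|_{L^p}\lesssim H$. Bernstein's inequality gives
$$\|E^{lo}\|_\infty\lesssim\sum_{1\le2^i\le4/t}2^{i(d/p-1)}H\lesssim t^{\gamma-1}H.$$
The function $z\mapsto E^{lo}(y+tz)$ has spectrum in $|\xi|\le2$. Its product with a translate of $\chi$ therefore obeys Gevrey-2 bounds of size $\|E^{lo}\|_\infty$. This settles the low frequencies.

With $P(\xi)=-i\xi|\xi|^{-2}(1-\psi(\xi))$, formula (3.3) also gives
$$E^{hi}(y+tz)=t\sum_j\int_{\mathbb R^d}\big(P(D)m_{y+tu,j}\big)(z-u)\,du.$$
For a function $m$ supported in $[-5,5]^d$, we claim that
$$\big\|rB\big(\chi\cdot(P(D)m)(\cdot-u)\big)\big\|\lesssim\langle u\rangle^{-d-1}\|Bm\|.$$
To see this, integrate by parts $d+1$ times in $\int\hat\chi(\xi-\xi')P(\xi')\hat m(\xi')e^{-iu\cdot\xi'}d\xi'$. Then use (2.2), the bound $|\partial^aP|\lesssim r^{-1}$, and the bound $\|B(z^am)\|\lesssim\|Bm\|$.

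After translation, Hölder's inequality on unit cubes gives, for every $u_0$,
$$t\int\langle u-u_0\rangle^{-d-1}h_j(y+tu)\,du\lesssim t^{1-d/p}\|h_j\|_{L^p}\le t^{\gamma-1}\|h_j\|_{L^p}.$$
Summing over $j$ completes the proof. ∎

Apply these two lemmas on $[0,1]$ with $\ell_0=\lambda$ and $\sigma'=\sigma-1$, and let $\bar S=\sup_\alpha S$. While the smallness hypothesis of Lemma 3 holds for $\bar S$, we have
$$\bar S(t)\lesssim t^{\gamma-1}\Big(\epsilon+\int_0^t\bar S\Big).$$
Hence $\bar S\lesssim\epsilon t^{\gamma-1}$. For large $K$, the hypothesis persists by continuity. With $\lambda_1=\lambda-\frac12\delta^{1/3}$, we obtain for $0<t\le1$

$$\|\mathcal E\|_{\lambda_1,\sigma}\lesssim\epsilon t^{\gamma-1},\qquad\|q\|_{\lambda_1,\sigma}\lesssim\epsilon,\qquad\|m\|_{\lambda_1,\sigma-1}\lesssim a_\alpha+\epsilon\mu_j.\tag{3.4}$$

## 4. Weights and resonances for $t\ge1$

Put $R=1+\delta r$, $\tau=tR^{-2/3}$ and $\Phi(u)=u^{1/4}/(1+u^{1/4})$. Define

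$$\Lambda=\lambda r^{1/3}-R^{1/3}\big[\Phi(t)+\Phi(\tau)+\Phi(\delta\tau)\big],\qquad A=r^{2s_0}e^{\Lambda}.$$

The three terms in brackets pay, respectively, for transport, for the linear term at high frequency, and for echoes. Define also

$$\Gamma=-\partial_t\Lambda,\qquad\kappa=1+r/t,\qquad\theta=t\Gamma/\kappa,\qquad\theta_-=\min(1,\theta),\qquad\omega=\kappa\theta_- .$$

Since $u\Phi'=\frac14\Phi(1-\Phi)$, we have

$$t\Gamma=R^{1/3}G,\qquad G\approx t^{-1/4}+\min(\tau,\tau^{-1})^{1/4}+\min\big(\delta\tau,(\delta\tau)^{-1}\big)^{1/4}.\tag{4.1}$$

As functions of $r$, the quantities $\Gamma$, $\omega$ and $\theta_-$ are symbols of orders $\frac12$, $1$ and $2$. As functions of $t$, the quantities $t\Gamma$, $\omega$ and $\theta_-$ have orders $\frac14$, $1$ and $2$.

The $r$-derivative of the term subtracted in $\Lambda$ lies in $[0,\delta^{1/3}r^{-2/3}]$. So $A$, multiplied by any symbol of order at most $s_0$, is a weight. With $\lambda'=\lambda-3\delta^{1/3}$,

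$$\lambda'r^{1/3}-3\le\Lambda\le\lambda_1r^{1/3},\qquad\int_1^\infty\Gamma\,dt\le3R^{1/3}.\tag{4.2}$$

Using (4.1), $R^{1/3}=(t/\tau)^{1/2}$ and $\kappa\ge R/(2t)$, we get

$$\Gamma\gtrsim\frac{1+\delta r^{1/3}}{t^2},\qquad\Gamma\gtrsim\frac{1}{t^{1/2}\tau^{1/4}(1+\tau)^{1/2}},\qquad\omega\gtrsim\frac{t^{1/2}}{(1+\tau)^{3/2}},\qquad\frac{\theta r}{t^2}\le\Gamma.\tag{4.3}$$

The resonant frequencies $\xi=tl$ are detected by
$$w(t,\xi)=\sum_{l\ne0}\langle\xi-tl\rangle^{-d-4}.$$

**Lemma 5.** *Fix $\xi$ and $1\le t_1\le t_2$. For every absolutely continuous $U\ge0$,*
$$\int_{t_1}^{t_2}\omega wU\,dt\lesssim U(t_1)+\int_{t_1}^{t_2}\big(\Gamma U+\theta_-(U')_+\big)\,dt.$$

*Proof.* Let $I\subset[1,\infty)$ be an interval with left endpoint $t_0$ and $\int_I\kappa\,dt/t\le1$. On $I$ the point $\xi/t$ moves by at most 1. Hence
$$\langle\xi-tl\rangle\gtrsim\langle l-\xi/t_0\rangle,\qquad\kappa\lesssim|l|\langle l-\xi/t_0\rangle.$$
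Since $\int\langle\xi-tl\rangle^{-2}dt\le\pi/|l|$, it follows that
$$\int_I\kappa w\,dt\lesssim\sum_l\langle l-\xi/t_0\rangle^{-d-1}\lesssim1.$$
Therefore the function
$$h(t)=\int_t^\infty\exp\Big(-\int_t^s\kappa(t')\frac{dt'}{t'}\Big)(\kappa w)(s)\,ds$$
satisfies $0\le h\lesssim1$ and $\kappa w=-h'+\kappa h/t$. Multiply this identity by $\theta_-U$ and integrate by parts. The result follows from $|\partial_t\theta_-|\lesssim\theta_-\kappa/t\le\Gamma$. ∎

Let $\mathcal D(s,t,\xi)=\int_s^t\Gamma(t',\xi)\,dt'$. Define two measures on $[1,T]\times\mathbb R^d$ by
$$\int h\,d\mathfrak m_0=\iint\Gamma h\,d\xi\,ds,\qquad\int h\,d\mathfrak m_1=\sum_{l\neq0}\int(\omega h)(s,sl)\,ds.$$

**Lemma 6.** *For $i=0,1$, the operator*
$$h\mapsto\int_{s\le t}\big(1+\mathcal D(s,t,\xi)\big)^{-2}\langle\xi-\xi'\rangle^{-d-6}h(s,\xi')\,d\mathfrak m_i(s,\xi')$$
*is bounded from $L^2(\mathfrak m_i)$ to $L^2(\mathfrak m_1)$, uniformly in $T$.*

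*Proof.* For every interval $I$ and every $\xi$,
$$\int_{I\times\mathbb R^d}\langle\xi-\xi'\rangle^{-d-5}\,d\mathfrak m_i(s,\xi')\lesssim1+\int_I\Gamma(s,\xi)\,ds.$$
For $i=0$ this holds because $\Gamma$ is a symbol. For $i=1$ it follows from Lemma 5 with $U=1$.

Cut the time axis at the integer values of $\mathcal D$. This shows that the integral of the kernel in $(s,\xi')$ is bounded. The same argument bounds its integral in $(t,\xi)$, because
$$(1+\mathcal D(s,t,\xi))^{-2}\lesssim\langle\xi-\xi'\rangle(1+\mathcal D(s,t,\xi'))^{-2}.$$
Schur's test now applies. ∎

## 5. Energy estimates

Fix $T\ge1$ and define
$$\|h\|_{\mathcal Z}^2=\sum_{k\ne0}\int_1^T(\omega A^2)(t,tk)\,|h(t,k)|^2\,dt,\qquad\eta=\epsilon+\|\mathbf 1_{|k|\le2N}\hat\rho\|_{\mathcal Z}.$$
Only the modes $|k|\le 2N$ enter $E$, and $\eta$ is finite and continuous in $T$. In Sections 5 and 6 we assume that $\eta/\delta$ is less than a small fixed constant.

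By (2.2), (4.2) and $\omega\gtrsim1/t$, Cauchy–Schwarz gives
$$\int_1^Tt\|\mathcal E\|_{3\lambda/4,s_0+1}\,dt\lesssim\sum_{0<|l|\le2N}\int_1^Tt\langle tl\rangle^{1-s_0}A(t,tl)|\hat\rho(t,l)|\,dt\lesssim\eta.$$
Together with (3.4), this lets us apply Lemma 3 with $\ell_0=\frac34\lambda$ and $\sigma'=s_0$. Put $\tilde a_\alpha=a_\alpha+\eta\mu_j$, so that $\int\tilde a_\alpha\,d\alpha\lesssim\eta$. On $[0,T]$ we obtain

$$|q|_*+|\nabla q|_*\lesssim\eta t^2\mathfrak e(t)\le\eta,\qquad|m|_*\lesssim\tilde a_\alpha,\qquad\int_0^Tt|\mathcal E|_*\,dt\lesssim\eta.\tag{5.1}$$

By (2.7) and (3.3),

$$|\hat\rho(t,k)|\lesssim\eta\,\Theta(tk),\qquad\Theta(\xi):=r^{-s_0}e^{-\frac23\lambda r^{1/3}}.\tag{5.2}$$

For the high norms, put $\Omega=\Gamma+\omega w$ and
$$[u]_B^2=\sup_{[1,T]}\|Bu\|^2+\int_1^T\|\Omega^{1/2}Bu\|^2\,dt.$$

**Lemma 7.** *Let $B(t,\cdot)$ be weights with $-\partial_t\log B\ge\Gamma$. If $\partial_tu+t^{-2}q\cdot\nabla u=f$, then*
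$$[u]_B\lesssim\mathcal R:=\|Bu(1)\|+\Big(\int_1^T\|\Omega^{-1/2}Bf\|^2dt\Big)^{1/2}+\int_1^Tt^{-2}|u|_*\|Bq\|\,dt.$$

*Proof.* By (5.1) and (4.3), the first term of (2.5), with $b=t^{-2}q$, is at most $C(\eta/\delta)\|\Gamma^{1/2}Bu\|^2$. It can be absorbed, so the energy identity gives
$$\sup_{[1,T]}\|Bu\|^2+\int_1^T\|\Gamma^{1/2}Bu\|^2dt\lesssim\mathcal R\,[u]_B.$$
Next apply Lemma 5 to $U=B^2|\hat u|^2$, for which
$$(U')_+\le2B^2|\hat u|\big(|\hat f|+t^{-2}|\widehat{q\cdot\nabla u}|\big).$$
Integrate in $\xi$, use (2.6) with $a=\theta_-$, and recall that $\theta_-r/t^2\le\Gamma$. This gives $\int_1^T\|(\omega w)^{1/2}Bu\|^2dt\lesssim\mathcal R\,[u]_B$ as well. ∎

Define
$$B_q=A\,r\,t^{-3/2}(1+\tau)^{-2},\qquad B_m=A\,\tau^{-1/4}(1+\tau)^{-3}.$$
Both satisfy the hypothesis of Lemma 7, and both are $O(r^{2s_0+1}e^{\lambda_1r^{1/3}})$.

**Proposition 8.** *We have $[q]_{B_q}\lesssim\eta$ and $[m]_{B_m}\lesssim\tilde a_\alpha$.*

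*Proof.* We apply Lemma 7. The data at $t=1$ are controlled by (3.4).

For $q$, the last term of $\mathcal R$ is $O(\eta[q]_{B_q})$ and is absorbed. For the source, start from $|\hat{\mathcal E}(\xi)|\le\sum_l|\hat E(l)|\,|\hat\chi(\xi-tl)|$. By (2.2) and Cauchy–Schwarz in $l$,
$$\|(\omega w)^{-1/2}B_q\,t\mathcal E\|^2\lesssim\sum_{0<|l|\le2N}\frac{t^2B_q^2}{|l|^2\omega}(t,tl)\,|\hat\rho(t,l)|^2.$$
At $\xi=tl$, (4.3) gives $tB_q/|l|\lesssim At^{1/2}(1+\tau)^{-2}\lesssim\omega A$. So the time integral is $O(\eta^2)$, which proves the first bound.

For $m$, we have $B_m\lesssim t^{1/2}B_q$. The last term of $\mathcal R$ is therefore $O(\eta\tilde a_\alpha)$. By (2.4), the right side $f$ of (3.2) satisfies
$$t^2\|\Gamma^{-1/2}B_mf\|\lesssim(\tilde a_\alpha+\mu_j)\|r\Gamma^{-1/2}B_mq\|+\eta\|\Gamma^{-1/2}B_mm\|+\eta\|r\Gamma^{-1/2}B_mM_j\|.$$
By (4.3), we have $t^{-2}rB_m\lesssim\Gamma B_q$ and $t^{-2}\lesssim\Gamma$. The source thus contributes
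$$O\big(\eta(\tilde a_\alpha+\mu_j)+\eta[m]_{B_m}\big)$$
to $\mathcal R$. Absorbing the last term proves the second bound. ∎

## 6. The density estimate

Let $\tau_0\in(0,1]$ be a constant to be chosen. Call $(t,k)$ *early* if $\tau(t,tk)<\tau_0$, and *late* otherwise. The function $t\mapsto\tau(t,tk)$ is increasing, so for each $k$ the early times form an initial interval.

At early points, $A\lesssim\tau_0^{1/4}B_m$. By (2.7) and Cauchy–Schwarz,
$$\sum_{k\ne0}(\omega B_m^2|\hat m|^2)(t,tk)\lesssim\|(\omega w)^{1/2}B_mm\|^2.$$
So (3.3), Minkowski's inequality and Proposition 8 give

$$\|\mathbf 1_{\rm early}\,\hat\rho\|_{\mathcal Z}\lesssim\tau_0^{1/4}\eta.\tag{6.1}$$

Now put $\mathcal K_k(s)=\psi(k/N)\,s\widehat M(sk)$ and
$$\mathcal N(t,k)=\hat\rho(t,k)+\int_1^t\mathcal K_k(t-s)\hat\rho(s,k)\,ds.$$

We use the Paley–Wiener–Gelfand theorem [GLS, Chapter 4], in the following form. Let $\varpi\ge1$ be continuous and submultiplicative on $[0,\infty)$, with $\log\varpi(s)=o(s)$. Suppose that $\mathcal K\in L^1(\varpi\,ds)$ and that its Laplace transform omits the value $-1$ on $\operatorname{Re}z\ge0$. Then the Volterra resolvent of $\mathcal K$ lies in $L^1(\varpi\,ds)$.

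Take $\varpi_k(s)=(1+s|k|)^{2s_0+1}e^{\lambda_0|sk|^{1/3}}$. By (1.2) and (2.7), $|\widehat M|\lesssim r^{-\sigma}e^{-\lambda_0r^{1/3}}$. Hence $\|\mathcal K_k\|_{L^1(\varpi_k)}\lesssim|k|^{-2}$. The resolvents are therefore uniformly bounded in $L^1(\varpi_k)$: a Neumann series handles large $k$, and the theorem handles the finitely many others.

The symbol bounds of Section 4 give
$$(\omega^{1/2}A)(t,tk)\le\varpi_k(t-s)\,(\omega^{1/2}A)(s,sk)\qquad(1\le s\le t).$$
By Young's inequality, $\|\hat\rho\|_{\mathcal Z}\lesssim\|\mathcal N\|_{\mathcal Z}$ and $\|\mathbf 1_{\rm early}\mathcal N\|_{\mathcal Z}\lesssim\|\mathbf 1_{\rm early}\hat\rho\|_{\mathcal Z}$. With (6.1), this yields

$$\|\hat\rho\|_{\mathcal Z}\lesssim\tau_0^{1/4}\eta+\|\mathbf 1_{\rm late}\,\mathcal N\|_{\mathcal Z},\tag{6.2}$$

with a constant independent of $\tau_0$.

**Proposition 9.** *We have $\|\mathbf 1_{\rm late}\,\mathcal N\|_{\mathcal Z}\le C\epsilon+C(\tau_0)\,\eta^2/\delta$.*

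*Proof.* **Step 1: an exact expansion.** Fix a late point $(t,k)$. Put $\xi=tk$ and $\beta=(1/s-1/t)\xi$. Let $P_\nu$ be the Taylor polynomial of $\exp$ of degree $\nu$. Along the flow of $s^{-2}q$, the derivative of $\beta\cdot q$ is $s\beta\cdot\mathcal E-s^{-2}\xi\cdot q$. So (3.1) gives

$$\frac d{ds}\int e^{-i\xi\cdot z}P_4(-i\beta\cdot q)\,n\,dz=-i\int e^{-i\xi\cdot z}\Big[s\beta\cdot\mathcal E\,P_3(-i\beta\cdot q)+\frac{\xi\cdot q}{s^2}\,\frac{(\beta\cdot q)^4}{24}\Big]n\,dz.$$

Multiply by $e^{-ik\cdot y}$ and integrate over $\alpha$ and over $s\in[1,t]$. The boundary term at $s=t$ is $\hat\rho(t,k)$. Since $s\beta=(t-s)k$, the constant term of $P_3$, with $n$ replaced by $M_j$, produces exactly $-\int_1^t\mathcal K_k(t-s)\hat\rho(s,k)\,ds$.

To write the other terms, let $u_0=m$ and $u_\nu=n\,q^{\otimes\nu}$ for $\nu\ge1$. Set
$$U_\nu(s,k',\zeta)=\int e^{-ik'\cdot y}\,\hat u_\nu(s,\zeta)\,d\alpha.$$
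With $\zeta=\xi-sl$, we obtain

$$\begin{aligned}|\mathcal N(t,k)|\lesssim{}&\sum_{\nu\le4}r^\nu|U_\nu(1,k,\xi)|+\int_1^t\frac r{s^2}|\beta|^4|U_5(s,k,\xi)|\,ds\\&+\sum_{\nu\le3}\ \sum_{0<|l|\le2N}\int_1^t\frac s{|l|}|\beta|^{\nu+1}|\hat\rho(s,l)|\,|U_\nu(s,k-l,\zeta)|\,ds.\end{aligned}\tag{6.3}$$

By (3.4), (2.4) and (2.7), the first sum is $O(\epsilon r^{5-\sigma}e^{-\lambda_1r^{1/3}})$. Its $\mathcal Z$-norm is $O(\epsilon)$.

**Step 2: inequalities at late points.** From now on, the functions of Sections 4 and 5 are evaluated at $(s,\xi)$ unless indicated otherwise, and $\mathcal D=\mathcal D(s,t,\xi)$. Write $a\preceq b$ to mean $a\le C(\tau_0)(1+\mathcal D)^Cb$. Such factors are harmless, because $A(t,\xi)=e^{-\mathcal D}A$.

We have $\mathcal D\gtrsim s\Gamma(1-s/t)$ and $|\beta|\le\kappa(1-s/t)$. Moreover, if $\tau<\tau_0/2$, then $[s,t]$ contains all times at which $\tau(\cdot,\xi)\in[\tau_0/2,\tau_0]$. In that case $\mathcal D\gtrsim\tau_0^{1/4}R^{1/3}\ge\tau_0^{1/4}\tau^{-1/2}$. Thus

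$$\theta|\beta|\preceq1,\qquad\tau^{-1}\preceq1.\tag{6.4}$$

Since $r\ge s$, we have $\kappa\le2r/s$, and so $\theta\ge\delta\tau G/2$. By (4.1) and (6.4), $G^{-1}\preceq\tau^{1/4}$. Hence

$$\frac\delta\theta\preceq\tau^{-3/4},\qquad\frac s{\kappa^2\theta^2}=\frac\tau{G^2}\preceq\tau^{3/2},\qquad\frac{\delta\tau}{G^2}\lesssim1+\theta^2.\tag{6.5}$$

For the last inequality, use $G\gtrsim(\delta\tau)^{1/4}$ when $\delta\tau\le1$. When $\delta\tau\ge1$, use $G\gtrsim(\delta\tau)^{-1/4}$ and $\theta\gtrsim(\delta\tau)^{3/4}$.

Let $W=\min(B_q,\delta^{-1}B_m)$, which is a weight. By (4.3), $A/\theta\le2Ar/(s^2\Gamma)\preceq\tau^3B_q$. By (6.5), $A/\theta\preceq\tau^3\delta^{-1}B_m$. Therefore

$$A/\theta\preceq\tau^3W.\tag{6.6}$$

Put $H_\nu(s,\zeta)=W(s,\zeta)\int|\hat u_\nu(s,\zeta)|\,d\alpha$. For $\nu\ge1$, (2.4) and (5.1) give
$$\|\Gamma^{1/2}Wu_\nu\|\lesssim\eta^{\nu-1}|n|_*\|\Gamma^{1/2}B_qq\|+\eta^\nu\big(\delta^{-1}\|\Gamma^{1/2}B_mm\|+\|\Gamma^{1/2}B_qM_j\|\big).$$
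By Proposition 8, (4.2) and $\eta\le\delta$,

$$\|H_0\|_{L^2(\mathfrak m_0)}\lesssim\eta/\delta,\qquad\|H_\nu\|_{L^2(\mathfrak m_0)}\lesssim\eta^\nu\quad(1\le\nu\le5).\tag{6.7}$$

By (2.7),

$$H_\nu(s,\zeta)\lesssim\int\langle\zeta-\xi'\rangle^{-d-7}H_\nu(s,\xi')\,d\xi'.\tag{6.8}$$

**Step 3: the remainder.** By $r/s^2\le\Gamma/\theta$ and (6.4)–(6.6),
$$A\,\frac r{s^2}|\beta|^4|U_5|\preceq\Gamma\,\theta^{-4}\,\frac A\theta\,|U_5|\preceq\delta^{-4}\,\Gamma H_5(s,\xi).$$
By (6.7), (6.8) and Lemma 6, this term contributes at most $C(\tau_0)\delta^{-4}\eta^5\le C(\tau_0)\eta^2/\delta$.

**Step 4: low-frequency field.** Consider the part of the last line of (6.3) where $\langle sl\rangle\le\langle\zeta\rangle$. Since $\tau\le s$, (6.4)–(6.6) give $A|\beta|^{\nu+1}\preceq\delta^{-\nu}s^3W$. By (2.3) and (5.2), $A$ times the integrand is
$$\preceq\eta\,\delta^{-\nu}s^4\langle sl\rangle^{-s_0}H_\nu(s,\xi-sl).$$
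Now use (6.8), the bound $1\lesssim s^2\Gamma(s,\xi')$, and $s^6\sum_{l\neq0}\langle sl\rangle^{d+7-s_0}\lesssim1$. The sum over $l$ is then
$$\preceq\eta\,\delta^{-\nu}\int\langle\xi-\xi'\rangle^{-d-7}(\Gamma H_\nu)(s,\xi')\,d\xi'.$$
Lemma 6 and (6.7) bound the contribution by $C(\tau_0)\eta^2/\delta$.

**Step 5: echoes.** It remains to treat $\langle\zeta\rangle<\langle sl\rangle$. Put $k'=k-l$. We claim that

$$|U_\nu(s,k',\zeta)|\lesssim c_\nu\langle\zeta\rangle^3\Theta(\zeta),\qquad c_0=\eta,\quad c_1=\frac\eta{\langle k'\rangle}+\eta^2,\quad c_2=\eta^2,\quad c_3=\eta^3.\tag{6.9}$$

For $\nu\ne1$, this follows from (5.1), (2.4) and (2.7). For $\nu=1$, equations (3.1) give
$$(nq)(s)=M_j\int_0^st'\mathcal E\,dt'+\int_0^s\Big[t'm\,\mathcal E-t'^{-2}\nabla\cdot(n\,q\otimes q)\Big]dt'.$$
By (5.1), the last integral is $O(\eta\tilde a_\alpha)$ in the norm $\|\cdot\|_{2\lambda/3,s_0-1}$. This accounts for the term $\eta^2$ in $c_1$. The first integral contributes
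$$\int_0^st'\hat E(t',k')\,\widehat M(\zeta-t'k')\,dt'$$
to $U_1$. This vanishes if $k'=0$. Otherwise, (5.2) bounds it by
$$C\eta|k'|^{-1}\langle\zeta\rangle^3\Theta(\zeta)\int_0^\infty t'\langle t'k'\rangle^{-3}dt'.$$
This proves (6.9).

Note that $\zeta=s(\beta+k')$, so $|\beta|\le|k'|+|\zeta|$. Also $\eta|\beta|\preceq\delta/\theta\preceq1$. Hence

$$\sum_{\nu\le3}c_\nu|\beta|^\nu\preceq\langle\zeta\rangle\big(\eta+\eta^2|\beta|^2\big)\le\langle\zeta\rangle\,\frac\eta\delta\,\big(\delta+\delta^2|\beta|^2\big).\tag{6.10}$$

The key inequality is

$$\frac{s|\beta|}{\kappa^2}\big(\delta+\delta^2|\beta|^2\big)\preceq\theta_-\langle\zeta\rangle.\tag{6.11}$$

By (6.4) and (6.5), its left side is
$$\preceq\theta\,\frac\tau{G^2}\Big(\delta+\frac{\delta^2}{\theta^2}\Big)\preceq\theta(1+\theta^2).$$
There are three cases.

- If $\theta\le1$, this bound is already (6.11).
- If $\theta>1$ and $|\beta|\ge\frac12$, then $\theta\preceq1$ by (6.4), and (6.11) follows.
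- If $\theta>1$ and $|\beta|<\frac12$, then $|\beta+k'|\ge|\beta|$ because $k'\in\mathbb Z^d$. So $s|\beta|\le|\zeta|$, which gives (6.11) directly.

Finally, $\kappa\lesssim|l|\langle\zeta\rangle$ and $\kappa\theta_-=\omega\lesssim\langle\zeta\rangle\,\omega(s,sl)$. Combine these with (2.3) and (6.9)–(6.11). We find that $A$ times the integrand, summed over $\nu$, is
$$\preceq\frac\eta\delta\,\langle\xi-sl\rangle^{7-s_0}\,(\omega A)(s,sl)\,|\hat\rho(s,l)|.$$
Lemma 6 with $i=1$ bounds this contribution by $C(\tau_0)\eta^2/\delta$. ∎

**Closing the bootstrap.** By (6.2) and Proposition 9,
$$\eta\le C_1\big(\epsilon+\tau_0^{1/4}\eta\big)+C(\tau_0)\,\frac{\eta^2}{K\epsilon},\qquad C_1\ge1.$$
Choose $\tau_0$ with $C_1\tau_0^{1/4}\le\frac12$, and then take $K$ large. The bound $\eta\le4C_1\epsilon$ then implies $\eta\le3C_1\epsilon$. Since $\eta=\epsilon$ at $T=1$, continuity gives $\eta\le3C_1\epsilon$ for all $T$.

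## 7. Proof of Theorem 1

### Decay and existence

Set $C_0=3K^{1/3}$, so that $\lambda'$ is as in (4.2). For $t\ge1$, Proposition 8, (2.7) and $\tau\le t$ give
$$|\hat\rho(t,k)|\lesssim\frac\epsilon{B_m(t,tk)}\lesssim\epsilon\,\langle tk\rangle^{4-2s_0}e^{-\lambda'\langle tk\rangle^{1/3}}.$$
For $t\le1$, use (3.4) instead. This proves (1.4), uniformly in $N$. Together with (3.4), it gives

$$\|E\|_\infty+t\|\nabla E\|_\infty\lesssim\epsilon\,\mathfrak e(t),\qquad\|E\|_{W^{1,\infty}}\lesssim\epsilon\,t^{-4}e^{-\lambda't^{1/3}}\quad(t\ge1).\tag{7.1}$$

For each $k\ne0$, the functions $\hat\rho^N(t,k)=\iint e^{-ik\cdot X^N}F_0$ are equicontinuous in $t$, because $|V^N-v|\le1$ and $F_0\in L^1$. Pass to a subsequence along which they converge for every $k$.

By (1.4), $E^N(t)$ converges in $C^1$ for each $t>0$. By (7.1), the convergence also holds in $L^1_tL^\infty_x$. Gronwall's lemma applied to (1.3) then gives uniform convergence of the characteristics on bounded time intervals.

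The limit is a global solution satisfying (1.4) and (7.1). Its characteristics preserve Lebesgue measure, since they are uniform limits of maps that do. In particular $F(t)\in L^1$.

### Uniqueness

Let $E_1$ be the field just constructed. Let $E_2$ be the field of another solution that agrees with it up to a time $T\ge0$. On a slightly longer interval $[0,T']$, both satisfy $\int_0^{T'}(\|E_i\|_\infty+t\|\nabla E_i\|_\infty)\,dt\le\frac14$.

Every convex combination $y+tZ$ of $X_1$ and $X_2$ then satisfies $|Z-v|\le\frac14$ and $|\nabla_vZ-I|\le\frac12$. It therefore pushes $|F_0|$ forward to a density bounded by
$$C\sum_j\int_{j+[-2,2]^d}\big(\mu_j+a_{x-tz,j}\big)\,dz\lesssim\varrho(t):=1+t^{-d/p}.$$

Let $Y(t)^2=\iint|X_1-X_2|^2|F_0|$. Integrate the gradient of a test function $\phi$ along the segment from $X_2$ to $X_1$. By Cauchy–Schwarz,
$$\Big|\int\phi\,(\rho_1-\rho_2)\Big|\lesssim\varrho^{1/2}\,Y\,\|\nabla\phi\|_2.$$
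Hence $\|E_1-E_2\|_2\lesssim\varrho^{1/2}Y$. Equation (1.3) now gives
$$\frac{Y(t)}t\lesssim\int_0^ts\big(\|\nabla E_1(s)\|_\infty+\varrho(s)\big)\frac{Y(s)}s\,ds.$$
The coefficient is integrable because $p>d/2$, and $Y(t)/t$ is bounded. So $Y=0$ on $[0,T']$. This proves (a).

### Scattering

The maps $(X-tV,V)$ form the flow of the divergence-free field
$$\big(-tE(t,x+tv),\ E(t,x+tv)\big).$$
Integrating (7.1) gives their uniform convergence, at the stated rate.

For $t\ge1$, this field has Lipschitz norm $O(\epsilon t^{-2})$. Its flow $\Psi_t$ from time 1 is therefore uniformly bi-Lipschitz, and $\Psi_t^{-1}$ converges uniformly too. We have $M+g(t)=(M+g(1))\circ\Psi_t^{-1}$, and $\Psi_t$ preserves measure. Approximating $M+g(1)$ by functions in $C_c$ proves convergence in $L^1$. This proves (b).

### Smooth data

Return to the truncated system, and put $\mathbf E_j=\chi(v-j)E(t,x+tv)$. Velocities change by less than 1, so $g=\sum_jg_j$, where $g_j$ is supported in $\{v\in j+[-2,2]^d\}$ and solves
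$$\partial_tg_j+\mathbf E_j\cdot(\nabla_v-t\nabla_x)g_j=-\mathbf E_j\cdot\nabla M_j,\qquad g_j(0)=\varphi_jf_0.$$

Lemma 2 holds verbatim on $\mathbb T^d\times\mathbb R^d$, with $r=\langle k,\xi\rangle$. Take $\ell(t)$ as in Lemma 3, with $\ell_0=\frac34\lambda$, and set
$$S(t)=\big\|\langle k,tk\rangle^{s_0}e^{\ell(t)\langle k,tk\rangle^{1/3}}\hat\rho(t,k)\big\|_{\ell^2(0<|k|\le2N)}.$$
By (2.2) and (2.7), applied for each $k$,
$$\|\mathbf E_j\|^\sharp_{\ell,s_0}\lesssim S\lesssim\sum_{j'}\|g_{j'}\|^\sharp_{\ell,s_0}.$$
While $\langle t\rangle S(t)$ is at most a small multiple of $\delta\mathfrak e(t)$, the energy estimate used in Lemma 3 gives
$$\|g_j(t)\|^\sharp_{\ell(t),s_0}\lesssim\|\varphi_jf_0\|^\sharp_{\lambda,\sigma}+\mu_j\int_0^tS.$$
For large $K$, Gronwall's lemma and continuity give $S\lesssim\epsilon$ on $[0,3]$.

For $t\ge3$, we have $\langle k,tk\rangle^{1/3}\le1.02\langle tk\rangle^{1/3}$. Since $0.97-\frac23\cdot1.02>\frac27$, estimate (1.4) gives
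$$S\lesssim\epsilon t^{-3},\qquad\|\mathbf E_j\|^\sharp_{2\lambda/3,s_0}\lesssim\epsilon t^{-3}e^{-\frac27\lambda t^{1/3}}.$$
The density bound in (c) follows from (1.4) for $t\ge3$, and from $S\lesssim\epsilon$ for $t\le3$.

The smallness condition on $S$ now holds for all times, so $\sum_j\|g_j(t)\|^\sharp_{\ell(t),s_0}\lesssim\epsilon$. The equation for $g_j$ and Young's inequality then yield
$$\sum_j\|\partial_tg_j\|^\sharp_{2\lambda/3,0}\lesssim\epsilon\,\langle t\rangle^{-2}e^{-\frac27\lambda t^{1/3}}.$$
The support of each $g_j$ meets only boundedly many supports of the $\varphi_{j'}$. Hence, for $t'\ge t$,
$$\|g(t')-g(t)\|_{\mathcal Y_{2\lambda/3,0}}\lesssim\epsilon\,e^{-\frac27\lambda t^{1/3}}.$$
Let $N\to\infty$ and then $t'\to\infty$, using Fatou's lemma. This proves (c). ∎
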